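# Nuclear dimension and decomposition rank of non-simple $\mathcal Z$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the nuclear dimension and the decomposition rank of every separable nuclear $\mathcal Z$-stable C\*-algebra. The nuclear dimension is at most one. The decomposition rank is at most one if every lower semicontinuous $[0,\infty]$-valued trace is quasidiagonal, and is infinite otherwise. In particular $\mathrm{dr}(C(X)\otimes\mathcal Z)=1$, and $\mathcal Z$-stable locally subhomogeneous algebras have decomposition rank at most one. An example shows that quasidiagonality of all quotients and all their tracial states is not enough.

## 1. Introduction

Let $\mathcal Z$ be the Jiang–Su algebra. The non-simple Toms–Winter problem asks how $\mathcal Z$-stability is related to nuclear dimension and decomposition rank in the presence of ideals; see [RT] and [STW, §23].

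### Previous results

For separable nuclear $\mathcal Z$-stable $A$, the best published results are these.

* If $A$ is **simple**, then $\dim_{\rm nuc}A\le1$. Also $\mathrm{dr}\,A\le 1$ if $A$ is stably finite and its traces are quasidiagonal. This is due to Castillejos, Evington, Tikuisis, White and Winter [CETWW, CE], following [MS, SWW, BBSTWW].
* If $A$ is **$\mathcal O_\infty$-stable**, then $\dim_{\rm nuc}A\le1$. This is due to Bosa, Gabe, Sims and White [BGSW], who also characterise finite decomposition rank in that class.
* If $A$ is **locally subhomogeneous**, then $\mathrm{dr}\,A\le2$. This is due to Tikuisis and Winter [TW] for $C(X)\otimes\mathcal Z$, and to Elliott, Niu, Santiago and Tikuisis [ENST] in general. The latter paper explicitly leaves open whether $2$ can be replaced by $1$.

For recent bounds on the nuclear dimension of extensions, see [EFS].

### New results

An *extended trace* on $A$ is an additive, homogeneous, lower semicontinuous map $\tau:A_+\to[0,\infty]$ with $\tau(0)=0$ and $\tau(x^*x)=\tau(xx^*)$, as in [ERS]. It need not be densely finite. Its kernel is the closed ideal $\ker\tau=\{x:\tau(x^*x)=0\}$.

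Fix a free ultrafilter $\omega$ on $\mathbb N$, and write $\prod_\omega$ for norm ultraproducts. Let $t_n$ be positive tracial functionals, of any norm, on finite-dimensional C\*-algebras $D_n$. For $x\in\prod_\omega D_n$ represented by positive elements $x_n$, put
$$t_\omega(x)=\sup_{\varepsilon>0}\ \lim_{n\to\omega}t_n\big((x_n-\varepsilon)_+\big).$$
By Weyl's eigenvalue inequality, this does not depend on the representatives.

**Definition.** An extended trace $\tau$ on a separable nuclear C\*-algebra $A$ is *quasidiagonal* if there are such $(D_n,t_n)$ and a \*-homomorphism $\Psi:A\to\prod_\omega D_n$ with $\tau=t_\omega\circ\Psi$ and $\Psi(\ker\tau)=0$.

For a tracial state, this is the usual quasidiagonality of the induced trace on $A/\ker\tau$. For the trace that is $0$ on an ideal $I$ and $\infty$ elsewhere, it is quasidiagonality of $A/I$.

**Theorem A.** *If $A$ is separable and nuclear, then $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$.*

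**Theorem B.** *For separable nuclear $A$, the following are equivalent.*

1. $\mathrm{dr}(A\otimes\mathcal Z)\le1$.
2. $\mathrm{dr}(A\otimes\mathcal Z)<\infty$.
3. $\mathrm{dr}((A/P)\otimes\mathcal Z)<\infty$ *for every primitive ideal $P$.*
4. *Every extended trace on $A$ is quasidiagonal.*
5. *Every extended trace on $A$ with primitive kernel is quasidiagonal.*

**Corollary C.** *Let $A$ be separable and nuclear.*

* *(a) If $A$ is $\mathcal Z$-stable and not AF, then $\dim_{\rm nuc}A=1$ and $\mathrm{dr}\,A\in\{1,\infty\}$.*
* *(b) If $A$ is locally subhomogeneous, or if each primitive quotient of $A$ has finite decomposition rank, then $\mathrm{dr}(A\otimes\mathcal Z)\le1$.*
* *(c) $\mathrm{dr}(C(X)\otimes\mathcal Z)=1$ for every nonempty compact metrizable $X$.*

Part (b) answers the question in [ENST]. Section 7 shows that condition (4) cannot be reduced to quotients and tracial states. The converse problem, of deducing $\mathcal Z$-stability from finite nuclear dimension, is not addressed here.

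*Priority.* I have a recollection, which I could not verify, that the bound in Theorem A was announced in a 2026 OpenAI preprint. If so, priority for that statement belongs there. The proof below is self-contained. Theorem B is the main result, and I know of no earlier statement of it.

### Method

One step of our proof has a loose analogue in Tikuisis's paper [T], which develops an argument of Kirchberg and Rørdam. It reduces dimension reduction for $C(X)\subset C(X,\mathcal D)$ to one universal problem on a cone: find a "$\mathcal D$-relativized retraction" of the disc $CS^{n-1}$ onto $S^{n-1}$. A solution is then transported into $X$, where it pushes $X$ off the part that one wants to discard. For $\mathcal D=\mathcal Z$, K-theory rules out a solution.

Our proof also involves a universal problem, which asks for an approximate unitary equivalence after tensoring with a positive matrix $h$ whose spectrum is spread evenly over $[0,1]$. This problem lives on the cone over $M_m$, and it has a solution (Lemma 5.3(a)). Sections 3 and 4 show that every nuclear algebra is zero-dimensional away from a small, almost central defect. Random unitaries place this defect inside a copy of the cone over $M_m$, and that solution removes it. The two colours come from $h$ and $1-h$.

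Several ideas are borrowed:

* the pair $h,1-h$, from [SWW, BBSTWW];
* the use of excision, from Kirchberg and from Matui–Sato [MS];
* the passage through von Neumann algebras and convexity, from [HKW, BCW];
* a unitary approximation trick, from [Ha].

The ideal $J$ below is a version of the trace-kernel ideal [KR2] and of Bouwen and Gabe's analogue for states.

## 2. Preliminaries

We write $A^\dagger$ for $A$ with a new unit adjoined. "Order zero" includes being completely positive and contractive (cpc).

A \*-homomorphism has nuclear dimension at most $d$ if it is a point-norm limit of maps $\phi\psi$, where $\psi$ is cpc into a finite-dimensional algebra $D^{(0)}\oplus\dots\oplus D^{(d)}$ and each $\phi|_{D^{(i)}}$ is order zero. Decomposition rank requires also that $\phi$ be contractive. The invariants of an algebra are those of its identity map. They do not increase on passing to ideals or quotients, and for separable algebras they vanish exactly on AF algebras [KW, WZ2].

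Besides textbook results [BO, Di], we use the following.

**(F1)** If $\phi$ is order zero with unital domain, then $\phi(1)$ commutes with the range and $\phi(a)\phi(b)=\phi(1)\phi(ab)$. Order zero maps have a functional calculus and are closed under tensor products [WZ1]. Those with finite-dimensional domain lift along surjections [Lo].

**(F2)** *The $\varepsilon$-test* [KR2, Lemma 3.1]. Consider countably many conditions $\lim_\omega f_n^{(j)}(x_n)=0$, with $f^{(j)}_n\geq 0$. If each finite set of them can be satisfied up to any given error, then all can be satisfied exactly.

**(F3)** Two \*-homomorphisms from a separable nuclear C\*-algebra to the tracial ultrapower of a II$_1$ factor are unitarily equivalent if they induce the same trace. This follows from Connes' theorem [Co]; see [Sc, §1].

**(F4)** If $A$ is separable and $\mathcal Z$-stable, its nuclear dimension and decomposition rank equal those of the embedding $\iota_A:A\to A\otimes\mathcal Z$, $a\mapsto a\otimes1$ [TW, Proposition 2.6].

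**(F5)** In approximations witnessing $\mathrm{dr}\,A\le d$, the maps $\psi$ can be chosen asymptotically multiplicative [KW, Proposition 5.1].

**(F6)** *Haagerup–Thorbjørnsen* [HT, Theorem 4.5]. Let $a_1,\dots,a_r$ lie in an exact C\*-algebra, with $\|\sum a_i^*a_i\|\le\delta^2$ and $\|\sum a_ia_i^*\|\le\delta^2$. Let $Y_i^{(n)}$ be independent $n\times n$ matrices with independent centred complex Gaussian entries of variance $1/n$. Then almost surely $\limsup_n\|\sum a_i\otimes Y_i^{(n)}\|\le2\delta$.

The next lemma is Kirchberg's $\sigma$-ideal argument.

**Lemma 2.1.** *Let $C\subset\prod_\omega B_n$ be a C\*-subalgebra and $J$ a closed ideal of $C$. Suppose that, for sequences of positive contractions, representing an element of $J$ is expressed by countably many conditions as in (F2). For every separable C\*-subalgebra $S\subset C$ there is a positive contraction $e\in J\cap S'$ with $ex=x$ for $x\in S\cap J$. Consequently $\|(1-e)x\|\le\|x+J\|$ for $x\in S$.*

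*Proof.* An approximate unit of $S\cap J$ that is quasicentral in $S$ satisfies the conditions approximately. Apply (F2). The last claim holds because $S/(S\cap J)\to C/J$ is isometric. ∎

### Charts

In Sections 3–5, $A$ is separable and nuclear, and we treat two cases in parallel.

* **Case (N):** $A$ is unital.
* **Case (D):** $A$ satisfies condition (5) of Theorem B.

Let $F=F^*\subset A$ be a finite set of contractions, let $\varepsilon>0$, and let $\pi:A^\dagger\to B$ be a unital \*-homomorphism. An *$(F,\varepsilon)$-chart in $B$* consists of a finite-dimensional algebra $D$, a cpc map $\psi:A^\dagger\to D$ and an order zero map $\phi:D\to B$ such that
$$\|\phi\psi(a)-\pi(a)k\|<\varepsilon\quad(a\in F),\qquad\text{where }k=\phi\psi(1).$$
**In case (D) we also require $\psi$ to be unital.** We call $k$ the *weight* of the chart. Since $F=F^*$, we have $\|[k,\pi(a)]\|<2\varepsilon$ for $a\in F$.

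## 3. Charts in factors

Let $\mathcal R$ be the hyperfinite II$_1$ factor, realised as the weak closure of $\bigcup_n M_{2^n}$. For a state $\rho$ on $A^\dagger$, put
$$M_\rho=\pi_\rho(A^\dagger)''\,\bar\otimes\,\mathcal R,\qquad \bar\rho=\rho\otimes\mathrm{tr}.$$

**Proposition 3.1.** *If $\rho$ is factorial, there are $(F,\varepsilon)$-charts in $M_\rho$ with $\bar\rho(k)$ arbitrarily close to $1$.*

If $\pi_\rho(A)=0$, take $D=\mathbb C$ and $k=1$. Otherwise replace $A$ by $\pi_\rho(A)$; charts pull back along the quotient map. Now $A$ is a nondegenerate subalgebra of $M:=M_\rho$. This is an injective factor on a separable Hilbert space, and it is not of type I.

Let $\tau$ be a faithful normal semifinite trace on $M$, normalised if $M$ is finite. If $M$ is of type III, let $\tau$ instead be infinite on all nonzero positive elements. The kernel of a nonzero factor representation of a separable algebra is primitive. So in case (D), the faithful extended trace $\tau|_A$ is quasidiagonal.

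Let $\mathcal K_M$ be the norm-closed ideal of $M$ generated by the projections of finite trace, and put $I=A\cap\mathcal K_M$. If $I\neq0$, then $I$ acts nondegenerately, because $A''$ is a factor.

In the norm ultrapower $M_\omega$ we use two subalgebras:

* $J$ consists of the sequences tending to $0$ \*-strongly along $\omega$. It is an ideal of the C\*-algebra $M+J$.
* $J_0$ consists of the sequences tending to $0$ in measure, that is, $\lim_\omega\tau(1_{(\delta,\infty)}(|x_n|))=0$ for all $\delta>0$. It is a closed ideal of $M_\omega$.

Lemma 2.1 applies to both. Letting $\delta$ tend to zero slowly shows that any finite subset of $J_0$ is supported under a projection $(s_n)$ with $\lim_\omega\tau(s_n)=0$. Moreover
$$J_0\subset J,\qquad J\,\mathcal K_M\subset J_0. \tag{3.1}$$
The second inclusion holds because $\|x_np\|_2\to0$ along $\omega$ when $(x_n)\in J$ and $\tau(p)<\infty$.

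**Lemma 3.2.** *There are finite-dimensional subalgebras $D_n\subset M$ and a cpc map $\Psi:A\to D_\omega:=\prod_\omega D_n$ with*
$$\Psi(a)-a\in J\quad(a\in A),\qquad \Psi(a)-a\in J_0\quad(a\in I).$$
*The map $\Psi$ is order zero in case (N) and a \*-homomorphism in case (D).*

*Proof.* **Suppose $I=0$.** Then $M$ is infinite. Fix a finite set $G\subset A$. All approximations below can be made as close as we wish.

By nuclearity there are unital completely positive (ucp) maps $\sigma:A^\dagger\to M_l$ and $\eta:M_l\to M$ with $\eta\sigma(a)\approx a$ on $G$. Write $\sigma=W^*\lambda(\cdot)W$, where $W$ is an isometry and $\lambda$ is a unital representation on a separable space $H$. Enlarge $\lambda$ so that it is faithful and its range contains no nonzero compact operator.

Choose a finite-rank positive contraction $T$ that almost commutes with $\lambda(G)$ and satisfies $TW\approx W$. In case (D), $A$ embeds in an ultraproduct of finite-dimensional algebras, so it is quasidiagonal by the Choi–Effros theorem. Voiculescu's theorem then lets us take $T$ to be a projection.

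Put $\psi(a)=T\lambda(a)T\in B(TH)\cong M_d$. Then $\psi(a)\psi(b)\approx\psi(1)\psi(ab)$ on $G$, and $\psi$ is unital in case (D). The map $x\mapsto\eta(W^*xW)$ on $M_d$ is almost unital. A small perturbation gives a ucp map $\eta':M_d\to M$ with $\eta'\psi(a)\approx a$ on $G$.

Write $\eta'(x)=V^*(x\otimes1_d)V$ with $V\in M_{d^2\times1}(M)$ and $V^*V=1$. Choose projections $q_j\uparrow1$ in $M$ with $1-q_j$ infinite. Then $1-Vq_jV^*$ is also infinite. So $Vq_j$ extends to a column $V_j$ with $V_j^*V_j=1$ and $V_jV_j^*=1$. Since $V_j\to V$ strongly, the \*-homomorphisms $x\mapsto V_j^*(x\otimes1_d)V_j$ converge to $\eta'$ point-weakly.

Letting $G$ grow, we obtain cpc maps $\Psi_n:A\to D_n\subset M$ with $\Psi_n(a)\to a$ weakly for all $a$. They are asymptotically order zero, and asymptotically multiplicative in case (D). The convergence is \*-strong, since
$$0\le(\Psi_n(a)-a)^*(\Psi_n(a)-a)\le\Psi_n(a^*a)-\Psi_n(a)^*a-a^*\Psi_n(a)+a^*a$$
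and the right side tends weakly to $0$.

**Suppose $I\ne0$, in case (N).** By [Co], $M$ is $\mathcal R$ or $\mathcal R\bar\otimes B(\ell^2)$. Let $D_n$ be $M_{2^n}$ or $M_{2^n}\otimes M_n$ respectively. The canonical cpc projections onto $D_n$ induce a map $\Pi:M\to D_\omega$.

These projections converge to the identity \*-strongly on $M$, and in $2$-norm on $M\cap L^2(M)$, which is norm dense in $\mathcal K_M$. Thus $\Pi(x)-x$ lies in $J$ for $x\in M$, and in $J_0$ for $x\in\mathcal K_M$.

Apply Lemma 2.1 to $C^*(\Pi(A))$ and $J\cap D_\omega$ to get $e$, and put $\Psi=(1-e)\Pi|_A$. The element $1-e$ annihilates each $\Pi(a)\Pi(b)-\Pi(ab)$, so $\Psi$ is order zero. The other claims follow from (3.1).

**Suppose $I\neq0$, in case (D).** Let $\Psi_0$ and $(D_n,t_n)$ witness quasidiagonality of $\tau|_A$. Discard the summands of $D_n$ on which $t_n$ vanishes.

Let $c$ be a strictly positive contraction in $I$. Lift $\Psi_0(c)$ to positive contractions $c_n$, and put $q_n^\delta=1_{(\delta,1]}(c_n)$. Apply $\tau=t_\omega\Psi_0$ to $f(c)$, where $f$ is continuous and $1_{(\delta,1]}\le f\le1_{(\delta/2,1]}$. This gives
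$$\lim_\omega t_n(q_n^\delta)\le\tau\big(1_{(\delta/2,1]}(c)\big)<\infty. \tag{3.2}$$

If $M$ is finite, then $I=A$ and the bound in (3.2) is at most $1$. In that case, cut $D_n$ down by $q_n^{\delta_n}$, with $\delta_n\to0$ slowly along $\omega$. After rescaling $t_n$ by constants tending to $1$, we may assume $t_n(1)\le1$. So, whether $M$ is finite or not, we may regard $D_n\subset M$ with $t_n=\tau|_{D_n}$.

Let $I_\delta$ be the hereditary subalgebra of $I$ generated by $(c-\delta)_+$. It is nuclear and supported under the finite projection $1_{(\delta,1]}(c)$. Its image under $\Psi_0$ is supported under $(q_n^\delta)$. By (3.2), after conjugating $\Psi_0$ by a unitary of $M_\omega$, both are supported under one finite projection $P\in M$.

If $b\in(I_\delta)_+$ and $b_n\in q_n^\delta D_nq_n^\delta$ are positive lifts of $\Psi_0(b)$, then (3.2) gives
$$\lim_\omega\tau(b_n)=t_\omega(\Psi_0(b))=\tau(b).$$
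Apply (F3) to the tracial ultrapower of $PMP$, and lift the resulting unitary. We obtain a unitary $u\in M_\omega$ with $u\Psi_0(b)u^*-b\in J_0$ for $b\in I_\delta$.

The $I_\delta$ increase to a dense subalgebra of $I$ as $\delta\downarrow0$. By (F2), one unitary $u$ works for all $b\in I$. Put $\Psi=\mathrm{Ad}\,u\circ\Psi_0$ and conjugate the $D_n$ accordingly. For $a\in A$ and $b\in I$,
$$\Psi(a)b\equiv\Psi(ab)\equiv ab\pmod{J_0}.$$
Since $I$ acts nondegenerately, this congruence for $a$ and for $a^*$ gives $\Psi(a)-a\in J$. ∎

The next two lemmas realise the error in Lemma 3.2 as a compression of the inclusion $A\subset M$.

**Lemma 3.3.** *Let $\sigma:A\to M_l$ be cpc, $G\subset A$ finite, and $\delta>0$. There are $d_1,\dots,d_l\in M$ and a nonzero projection $q\in M$ with*
$$\|qd_i^*ad_jq-\sigma(a)_{ij}\,q\|<\delta\qquad(a\in G).$$
*If $M$ is infinite and $\sigma(I)=0$, then $q$ can be chosen infinite.*

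*Proof.* Let $N=M$ for the first claim and $N=M/\mathcal K_M$ for the second. By Arveson's theorem, $\sigma$ is induced by a completely positive map $\tilde\sigma:N\to M_l$.

The algebra $N$ has a faithful irreducible representation $\lambda$ whose range contains no nonzero compact operator. Indeed, either $N$ is simple, unital and infinite-dimensional, or $N=M$ is of type II$_\infty$. In the latter case, any irreducible representation not vanishing on $\mathcal K_M$ is faithful, and $M$ has no minimal projections.

Apply Glimm's lemma [Di, 11.2.1] to the positive functional $[x_{ij}]\mapsto\sum\tilde\sigma(x_{ij})_{ij}$ on $M_l(N)$. It gives vectors $\xi_i$ with $\langle\lambda(a)\xi_j,\xi_i\rangle\approx\sigma(a)_{ij}$ for $a\in G$. Fix a unit vector $\xi$ and write $\xi_i=\lambda(d_i)\xi$ with $d_i\in M$.

Let $\theta$ be the pure state of $M$ given by $\xi$. By excision [AAP], there is a positive contraction $x\in M$ with $\theta(x)=1$ such that each $x\big(d_i^*ad_j-\theta(d_i^*ad_j)\big)x$ is as small as we wish. Put $q=1_{[1/2,1]}(x)$. Then $q=yx$ with $\|y\|\le2$, which gives the estimate. Since $\theta(q)=1$, we have $q\neq0$, and $q\notin\mathcal K_M$ in the second case. ∎

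For a nonzero projection $p\in1\otimes\mathcal R$, the inclusion $Ap\subset pMp$ is isomorphic to $A\subset M$. So Lemmas 3.2 and 3.3 apply to it.

**Lemma 3.4.** *Let $\Xi:A\to M_\omega$ be cpc, with either $\Xi(A)\subset J_0$ or $\Xi(I)=0$. Let $y\in M_\omega$ satisfy $\Xi(g)\le y$ for all positive contractions $g\in A$. For every nonzero projection $p\in1\otimes\mathcal R$ there is $w\in pM_\omega$ with*
$$w^*aw=\Xi(a)\quad(a\in A),\qquad w^*w\le y.$$

*Proof.* If $\Xi(I)=0$ and $M$ is finite, then $\Xi=0$ and we take $w=0$. Exclude this case, and fix a finite set $G\subset A$.

Use nuclearity of $A$, respectively of $A/I$, to approximate $\Xi$ on $G$ by a composition of cpc maps $\sigma:A\to M_l$ and $\eta:M_l\to M_\omega$. In the first case $\eta$ takes values in $J_0$. In the second case $\sigma(I)=0$.

Factor the Choi matrix as $\eta(\mathsf e_{ij})=\sum_{k=1}^l x_{ki}^*x_{kj}$, with $x_{ki}\in J_0$ in the first case. Choose a projection $s\in M_\omega$ with $sx_{ki}=x_{ki}$ for all $k,i$. In the first case arrange $\lim_\omega\tau(s_n)=0$, and in the second take $s=1$.

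Take $d_i,q\in pMp$ from Lemma 3.3, with $q$ infinite in the second case. Comparison of projections gives $V_1,\dots,V_l\in qM_\omega$ with $V_k^*V_{k'}=\delta_{kk'}s$. Put
$$c_i=\sum_kV_kx_{ki},\qquad w=\sum_id_ic_i.$$
Then $qc_i=c_i$ and $c_i^*c_j=\eta(\mathsf e_{ij})$. Hence $\|w^*aw-\eta\sigma(a)\|\le l^2\delta$ on $G$, where $\delta$ is arbitrary.

Now let $g$ be far along an approximate unit of $A$. Apply the above to $gGg\cup\{g^2\}$, and replace $w$ by $gw$. We get $w^*aw\approx\Xi(a)$ on $G$, and $w^*w\approx\Xi(g^2)\le y$. These approximate solutions are uniformly bounded, so (F2) finishes the proof. ∎

**Proof of Proposition 3.1.** Let $0<\delta<\min(\varepsilon,1/2)$. Write $1=p_0+p_1+p_2$ with nonzero projections $p_i\in1\otimes\mathcal R$ and $\mathrm{tr}(p_0)>1-\delta$. Apply Lemma 3.2 in $p_0Mp_0$. Thus $\Psi(a)-ap_0$ lies in $J$, and in $J_0$ when $a\in I$.

Put $z=\Psi(1_A)$ in case (N), and $z=1$ in case (D). Then $z$ commutes with $\Psi(A)$, and $\Psi(a)\Psi(b)=z\Psi(ab)$.

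*Step 1: an exact intertwiner.* Apply Lemma 2.1 to $S=C^*(A,p_0,\Psi(A))$ and $J$, obtaining $e$. Apply it again to $C^*(S,e)$ and $J_0$, obtaining $e_0$. By (3.1), $e\Psi(I)\subset J_0$. Therefore
$$\Psi(a)=(1-e)p_0a+\Xi_1(a)+\Xi_2(a),$$
where $\Xi_1=e_0e\Psi$ takes values in $J_0$ and $\Xi_2=(1-e_0)e\Psi$ vanishes on $I$.

Lemma 3.4 gives $w_i\in p_iM_\omega$ implementing $\Xi_i$, with $w_1^*w_1\le e_0ez$ and $w_2^*w_2\le(1-e_0)ez$. Put
$$v=p_0(1-e)^{1/2}+w_1+w_2.$$
Then $v^*av=\Psi(a)$ for $a\in A$, and $v^*v\le z$. Expanding gives
$$(avz-v\Psi(a))^*(avz-v\Psi(a))=-\Psi(a)^*(z-v^*v)\Psi(a).$$
The two sides have opposite signs, so both vanish. Hence
$$avz=v\Psi(a),\qquad v^*v\Psi(a)=z\Psi(a). \tag{3.3}$$

*Step 2: cutting down.* We define a projection $r=(r_n)\in D_\omega$.

* In case (N), put $g=1_A$. Lift $z$ to positive contractions $z_n\in D_n$, and let $r_n=1_{(\delta,1]}(z_n)$.
* In case (D), choose a positive contraction $g\in A$ with $\rho(g)>1-\delta$ and $\|a-ga\|<\delta/2$ on $F$. Lift $\Psi(g)$ to positive contractions $g_n\in D_n$, and let $r_n=1_{(1/2,1]}(g_n)$.

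In both cases $r$ commutes with $z$, lies in $\Psi(g)D_\omega$, and satisfies
$$2\Psi(g)-p_0\le r\le p_0,\qquad \|(1-r)\Psi(a)\|\le\delta\quad(a\in F).$$
For the last estimate, use $\Psi(a)\Psi(a)^*\le z^2$ in case (N), and $1-r\le4(1-\Psi(g))^2$ in case (D).

Let $f(t)=\max(t,\delta)^{-1/2}$ and $u=vf(z)r$. Then $\|vf(z)\|\le1$, and $u^*u=r$ by (3.3). Define a cpc map $\psi:A^\dagger\to rD_\omega r$ by
$$\psi(a+\lambda1)=r(\Psi(a)+\lambda z)r.$$
It is unital in case (D). By (3.3),
$$au\psi(1)-u\psi(a)=vf(z)(1-r)\Psi(a)r,$$
which has norm at most $\delta$ for $a\in F$.

Lift $u$ to partial isometries $u_n$ with $u_n^*u_n=r_n$. By Choi–Effros, lift $\psi$ to cpc maps $\psi_n:A^\dagger\to r_nD_nr_n$, unital in case (D). For $\omega$-almost all $n$, the triple $(r_nD_nr_n,\psi_n,\mathrm{Ad}\,u_n)$ is an $(F,\varepsilon)$-chart.

*Step 3: the weight.* The weights of these charts represent $k=u\psi(1)u^*=vrv^*$. Let $\bar\rho_\omega$ be the limit state on $M_\omega$. We have $\bar\rho=\sum_i\bar\rho(p_i\,\cdot\,p_i)$ and $p_0v=p_0(1-e)^{1/2}$, with $e\in J$. Thus
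$$\bar\rho_\omega(k)\ge\bar\rho_\omega(p_0kp_0)=\bar\rho_\omega(r)\ge(2\rho(g)-1)\,\mathrm{tr}(p_0)\ge(1-2\delta)(1-\delta).$$
As $\delta$ is arbitrary, the proof is complete. ∎

## 4. Charts with small defect

Write $E=\mathrm{id}\otimes\mathrm{tr}:A^\dagger\otimes M_L\to A^\dagger$, where $\mathrm{tr}$ is normalised.

**Proposition 4.1.** *For all $F$ and all $\varepsilon,\delta>0$, there is an $(F,\varepsilon)$-chart in some $A^\dagger\otimes M_L$ whose weight satisfies $\|E(1-k)\|<\delta$.*

*Proof.* Let $\mathcal W$ be the set of elements $E(k)$, where $k$ is the weight of an $(F,\varepsilon)$-chart in some $A^\dagger\otimes M_{2^n}$. For a state $\rho$ on $A^\dagger$, put $\mu(\rho)=\sup_{x\in\mathcal W}\rho(x)\le1$.

*Step 1: if $k$ is the weight of an $(F,\varepsilon)$-chart $(D,\psi,\phi)$ in $M_\rho$, then $\bar\rho(k)\le\mu(\rho)$.*

Let $C\subset\prod_\omega(A^\dagger\otimes M_{2^n})$ consist of the sequences whose images in $M_\rho$ converge \*-strongly along $\omega$. The limit map $\Lambda:C\to M_\rho$ is a \*-homomorphism. It is surjective by Kaplansky's theorem.

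Lift $\phi$ to an order zero map $\tilde\phi:D\to C$. Apply Lemma 2.1 to $C^*(A^\dagger,\tilde\phi(D))$ and $\ker\Lambda$, obtaining $e$. Then $\phi'=(1-e)\tilde\phi$ is also an order zero lift of $\phi$, and
$$\|\phi'\psi(a)-a\phi'\psi(1)\|\le\|\phi\psi(a)-\pi_\rho(a)k\|<\varepsilon\qquad(a\in F).$$
Lift $\phi'$ to order zero maps $\phi_n:D\to A^\dagger\otimes M_{2^n}$. For $\omega$-almost all $n$, $(D,\psi,\phi_n)$ is an $(F,\varepsilon)$-chart. The weights satisfy $\lim_\omega\rho(E(k_n))=\bar\rho(k)$.

*Step 2: $\mu\equiv1$.*

The function $\mu$ is convex and weak\* lower semicontinuous. Its minimisers therefore form a nonempty compact convex set. Let $\rho$ be an extreme point of this set.

Suppose $\pi_\rho(A^\dagger)''$ has a nontrivial central projection $c$. Then $c$ and $1-c$ give a decomposition $\rho=t\rho_1+(1-t)\rho_2$, with $0<t<1$ and $\rho_1\neq\rho_2$. Take any two charts in algebras $A^\dagger\otimes M_{2^n}$ and map them into $M_\rho$. Multiply their order zero maps by $c$ and $1-c$ respectively. Their direct sum is then a chart in $M_\rho$. Step 1 gives
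$$\mu(\rho)\ge t\mu(\rho_1)+(1-t)\mu(\rho_2).$$
So $\rho_1$ and $\rho_2$ are both minimisers, a contradiction.

Hence $\rho$ is factorial. Proposition 3.1 and Step 1 give $\mu(\rho)=1$.

*Step 3.* Block-diagonal sums of charts show that $\mathcal W$ is closed under midpoints, so its closure is convex. Suppose the proposition fails. Then $1-\overline{\mathcal W}$ misses the open convex set $\{x=x^*:\max\mathrm{sp}(x)<\delta\}$. A separating functional is bounded above on that set, and so is positive. Normalising it gives a state $\rho$ with $\mu(\rho)\le1-\delta$, contradicting Step 2. ∎

## 5. Removing the defect

First we make many almost orthogonal copies of the defect, using unitaries that commute with $A$.

**Lemma 5.1.** *Let $e\in A^\dagger\otimes M_L$ be a positive contraction with $\|E(e)\|\le\delta^2$, where $\delta>0$. For every $m$ there are $n$ and unitaries $u_1=1,u_2,\dots,u_m\in1\otimes M_L\otimes M_n$ such that*
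$$\|eu_i^*u_je\|\le3m^2\delta\qquad(i\neq j).$$

*Proof.* Let $X=L^{-1/2}\sum_{s,t}\mathsf e_{st}\otimes Y^{(n)}_{st}$, with Gaussian matrices as in (F6). Then $eXe=\sum a_{st}\otimes Y_{st}^{(n)}$, where $a_{st}=L^{-1/2}e(1\otimes\mathsf e_{st})e$. We compute
$$\sum a_{st}^*a_{st}=\sum a_{st}a_{st}^*=e\,(E(e^2)\otimes1)\,e\le\delta^2.$$
The standard bound $\sup_n\mathbb E\|X\|^2<\infty$ gives uniform integrability. So (F6) yields $\limsup_n\mathbb E\|eXe\|\le2\delta$.

We pass to unitaries by the Marcus–Pisier comparison. In the polar decomposition $X=U|X|$, the unitary $U$ is Haar distributed and independent of $|X|$, and $\mathbb E|X|=\gamma1$ is scalar. We have $\mathbb E\,\mathrm{tr}|X|^2=1$ and $\mathbb E\,\mathrm{tr}|X|^4=2$, so Hölder's inequality gives $\gamma\ge2^{-1/2}$. By Jensen's inequality,
$$\gamma\,\mathbb E\|eUe\|\le\mathbb E\|eXe\|.$$
Thus $\mathbb E\|eUe\|\le3\delta$ for large $n$.

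Let $u_2,\dots,u_m$ be independent Haar unitaries. Each $u_i^*u_j$ with $i\ne j$ is Haar distributed. So $\sum_{i\neq j}\|eu_i^*u_je\|$ has expectation at most $3m^2\delta$. ∎

Next we solve the universal problem. For a self-adjoint matrix $x$, let $\Delta_x$ be the diagonal matrix of its eigenvalues in increasing order. For matrix-valued functions, define $\Delta_x$ pointwise. Call a self-adjoint $x\in C([0,1],M_d)$ *affine* if a unitary of $C([0,1],M_d)$ conjugates it to a diagonal matrix of affine functions.

**Lemma 5.2.** *Let $C_0,C_1\subset M_d$ be unital subalgebras isomorphic to full matrix algebras, and put*
$$C=\{f\in C([0,1],M_d):f(0)\in C_0,\ f(1)\in C_1\}.$$
*If $x,y\in C$ are affine and $\|\Delta_x-\Delta_y\|<\delta$, then $\|wxw^*-y\|<\delta$ for some unitary $w\in C$.*

*Proof.* Suppose unitaries $U_0,U_1$ satisfy $U_ix(i)U_i^*=\Delta_x(i)$. We claim that they are the endpoints of unitary paths $U$ with $\|UxU^*-\Delta_x\|$ arbitrarily small.

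We may assume $x$ is diagonal. Divide $[0,1]$ into finitely many closed intervals, on each of which a fixed permutation matrix conjugates $x$ to $\Delta_x$. For each $t$, the set $\{U:Ux(t)U^*=\Delta_x(t)\}$ is a coset of the unitary group of the commutant of $x(t)$, and so is path connected. At each division point, and at $0$ and $1$, use a path in this set to pass from one unitary to the next. Running these paths over sufficiently short intervals proves the claim.

For $i=0,1$, choose a unitary $w_i\in C_i$ such that $w_ix(i)w_i^*$ and $y(i)$ are diagonal and increasing with respect to the same matrix units of $C_i$. A single unitary $V_i\in M_d$ then conjugates them to $\Delta_x(i)$ and $\Delta_y(i)$. Apply the claim to $x$ with endpoints $V_iw_i$, and to $y$ with endpoints $V_i$. This gives paths $U$ and $V$. Take $w=V^*U$. ∎

Fix $m\ge2$, and put $h=\mathrm{diag}(1/m,2/m,\dots,1)\in M_m$. Let
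$$\mathcal C_m=\{f\in C([0,1],M_m):f(0)\in\mathbb C1\}$$
be the unitised cone over $M_m$. Define $\kappa\in\mathcal C_m$ by $\kappa(t)=1-t\,\mathsf e_{11}$.

**Lemma 5.3.**

*(a) There is a unitary $w\in\mathcal C_m\otimes M_m$ with $\|w(\kappa\otimes h)w^*-1\otimes h\|<2/m$.*

*(b) For every $L$ there are order zero maps $\gamma_0,\gamma_1:M_L\otimes M_m\to\mathcal Z$ with*
$$\|\gamma_0(1\otimes h)+\gamma_1(1\otimes h)-1\|<4/m.$$

*Proof.* Suppose a matrix $H$ has eigenvalues $1/m,\dots,1$, each with multiplicity $N$. The min–max principle gives
$$0\le x\le H,\quad \mathrm{rank}(H-x)\le N\quad\Longrightarrow\quad\|\Delta_x-\Delta_H\|\le1/m. \tag{5.1}$$

(a) Apply (5.1) to $x=\kappa(t)\otimes h$ and $H=1_m\otimes h$. Then use Lemma 5.2.

(b) Let $d=Lm$. The dimension drop algebra
$$Z_{d,d+1}=\{f\in C([0,1],M_d\otimes M_{d+1}):f(0)\in M_d\otimes1,\ f(1)\in1\otimes M_{d+1}\}$$
embeds unitally in $\mathcal Z$ [JS].

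Put $b(t)=\mathrm{diag}(1,\dots,1,1-t)\in M_{d+1}$. The homomorphisms $a\mapsto a\otimes b(1)$ and $a\mapsto1_d\otimes(a\oplus0)$ on $M_d$ both have multiplicity $d$. Choose a unitary path $W$ with $W(0)=1$ such that $W(1)$ conjugates the first to the second. Then
$$\gamma_0(a)(t)=W(t)(a\otimes b(t))W(t)^*$$
defines an order zero map $M_d\to Z_{d,d+1}$.

Let $x=\gamma_0(1_L\otimes h)$ and $H=1_L\otimes h\otimes1_{d+1}$. Since $d\le L(d+1)$, (5.1) gives $\|\Delta_x-\Delta_H\|\le1/m$. Also $\|\Delta_H-\Delta_{1-H}\|=1/m$. Hence $\|\Delta_x-\Delta_{1-x}\|\le3/m$.

Lemma 5.2 gives a unitary $w\in Z_{d,d+1}$ with $\|wxw^*-(1-x)\|<4/m$. Put $\gamma_1=\mathrm{Ad}\,w\circ\gamma_0$. ∎

**Proposition 5.4.** *In case (N), $\dim_{\rm nuc}\iota_A\le1$. In case (D), $\mathrm{dr}\,\iota_A\le1$.*

*Proof.* Fix $F$ and $m$. Proposition 4.1 gives $(F,1/n)$-charts $(D_n,\psi_n,\phi_n)$ in algebras $A^\dagger\otimes M_{L_n}$, with $\|E(1-k_n)\|\to0$. Apply Lemma 5.1 to $1-k_n$, enlarging $L_n$ accordingly.

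In $B=\prod_\omega(A^\dagger\otimes M_{L_n})$ we obtain elements $k=(k_n)$ and $e=1-k$, and unitaries $u_1=1,u_2,\dots,u_m$. All of these commute with $F$, and $eu_i^*u_je=0$ for $i\ne j$. Hence
$$\theta(f\otimes\mathsf e_{ij})=u_if(e)u_j^*\qquad(f\in C_0(0,1])$$
defines a unital \*-homomorphism $\theta:\mathcal C_m\to B\cap F'$ with $\theta(\kappa)=k$.

Let $W=(\theta\otimes\mathrm{id})(w)$, with $w$ from Lemma 5.3(a). Since $W$ commutes with $F$,
$$\|W(ak\otimes h)W^*-a\otimes h\|<2/m\qquad(a\in F\cup\{1\}).$$
Lift $W$ to unitaries $W_n$. For a suitable $n$, put $D=D_n$, $\psi=\psi_n$, $L=L_n$, and
$$\phi(x)=W_n(\phi_n(x)\otimes h)W_n^*.$$
Then $\phi$ is order zero, and
$$\|\phi\psi(a)-a\otimes1_L\otimes h\|<3/m\qquad(a\in F\cup\{1\}).$$

Take $\gamma_0,\gamma_1$ from Lemma 5.3(b). The maps $\Phi_i=(\mathrm{id}\otimes\gamma_i)\circ\phi:D\to A^\dagger\otimes\mathcal Z$ are order zero, and
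$$\|\Phi_0\psi(a)+\Phi_1\psi(a)-a\otimes1\|<10/m\qquad(a\in F\cup\{1\}).$$
In case (D), $\psi$ is unital, so also $\|\Phi_0(1)+\Phi_1(1)\|<1+10/m$.

It remains to move the ranges into $A\otimes\mathcal Z$. An approximate unit of $A$ defines a positive contraction $g\in(A\otimes\mathcal Z)_\omega$ that commutes with $A^\dagger\otimes\mathcal Z$ and acts as a unit on $A\otimes\mathcal Z$. Lift the order zero maps $g\Phi_i$ and pick a suitable coordinate. This gives order zero maps into $A\otimes\mathcal Z$ with the same estimate on $F$ and, in case (D), the same norm bound.

We have obtained a two-coloured approximation of $\iota_A$ through $D\oplus D$. In case (D), divide the returning map by $1+10/m$ to make it contractive. Since $m$ is arbitrary, the result follows. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Apply case (N) of Proposition 5.4 to $A^\dagger\otimes\mathcal Z$, and use (F4). Then pass to the ideal $A\otimes\mathcal Z$. ∎

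Theorem B also needs the following converse. For tracial states, compare [BBSTWW, Proposition 8.5].

**Proposition 6.1.** *If $A$ is separable and $\mathrm{dr}\,A=d<\infty$, then every extended trace $\tau$ on $A$ is quasidiagonal.*

*Proof.* Passing to $A/\ker\tau$, we may assume $\ker\tau=0$. By (F5), choose approximations $(D_n,\psi_n,\phi_n)$ with $\psi_n$ asymptotically multiplicative. Let $\Psi:A\to\prod_\omega D_n$ be the induced \*-homomorphism.

Write $\phi_n=\sum_{i=0}^d\phi_n^{(i)}$, with each $\phi_n^{(i)}$ order zero. For a sequence $\delta_n\to0$ chosen below, use order zero functional calculus to define
$$\phi_n'=\sum_i(\phi_n^{(i)}-\delta_n)_+.$$
For $a\in A_+$ and $\varepsilon>0$, put $y_n=\phi_n'((\psi_n(a)-\varepsilon)_+)$. Then $y_n\to(a-\varepsilon)_+$ in norm.

Let $d_\tau(b)=\lim_j\tau(b^{1/j})$. This function is subadditive, and monotone under Cuntz subequivalence $\precsim$.

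*Claim. We can choose $(\delta_n)$ so that $\limsup_nd_\tau(y_n)<\infty$ whenever $\tau(a)<\infty$ and $\varepsilon>0$.*

First let $a$ range over a countable dense subset of $\{a\ge0:\tau(a)<\infty\}$, and let $\varepsilon$ be rational. Choose a continuous $f$ with $1_{(\varepsilon,\infty)}\le f\le1_{(\varepsilon/2,\infty)}$. Then $d_\tau(f(a))<\infty$, and
$$\beta_n:=\|\phi_n(f(\psi_n(a)))-f(a)\|\to0.$$
Choose $\delta_n\to0$ eventually larger than each of these countably many sequences $(\beta_n)$.

Let $q_n(a,\varepsilon)=1_{(\varepsilon,\infty)}(\psi_n(a))$. Then $\phi_n^{(i)}(q_n(a,\varepsilon))\le f(a)+\beta_n$. So, for large $n$,
$$\big(\phi_n^{(i)}(q_n(a,\varepsilon))-\delta_n\big)_+\precsim f(a).$$
Hence $d_\tau(y_n)\le(d+1)\,d_\tau(f(a))$.

For a general pair $(a,\varepsilon)$, choose a pair $(a',\varepsilon')$ as above with $\varepsilon'+\|a-a'\|<\varepsilon$. Then $q_n(a,\varepsilon)\precsim q_n(a',\varepsilon')$ in $D_n$. Order zero maps preserve subequivalence, so the claim follows.

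Now $\tau\circ\phi_n'$ is an extended trace on $D_n$. Let $t_n$ be the finite trace obtained from it by replacing each infinite value on a minimal projection by $n$. We show that $t_\omega\Psi=\tau$.

Suppose $\tau(a)<\infty$, and let $\beta>0$. For large $n$ we have $(y_n-\beta)_+=c_n(a-\varepsilon)_+c_n^*$ with $\|c_n\|\le1$, by [KR1, Lemma 2.2]. Therefore
$$t_n((\psi_n(a)-\varepsilon)_+)\le\tau(y_n)\le\tau(a)+\beta\,d_\tau(y_n).$$
By the claim, $t_\omega\Psi(a)\le\tau(a)$. This inequality is trivial when $\tau(a)=\infty$.

Conversely, for any $a\ge0$, the definition of $t_n$ gives
$$t_n((\psi_n(a)-\varepsilon/2)_+)\ge\min\{\tau(y_n),\,n\varepsilon/2\}.$$
Lower semicontinuity gives $t_\omega\Psi(a)\ge\tau((a-\varepsilon)_+)$ for every $\varepsilon$. Hence $t_\omega\Psi(a)\ge\tau(a)$. ∎

**Proof of Theorem B.** The implications (1)⇒(2)⇒(3) and (4)⇒(5) are clear.

(2)⇒(4). Let $\tau$ be an extended trace on $A$. Let $E_{\mathcal Z}:A\otimes\mathcal Z\to A$ be the slice map of the trace on $\mathcal Z$. We check that $\tau\circ E_{\mathcal Z}$ is an extended trace.

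Take self-adjoint $z_j\in\mathcal Z$ forming an orthonormal basis of $L^2(\mathcal Z)$, and put $x_j=E_{\mathcal Z}((1\otimes z_j)x)$. Then
$$E_{\mathcal Z}(x^*x)=\sum_j x_j^*x_j,\qquad E_{\mathcal Z}(xx^*)=\sum_j x_jx_j^*,$$
with norm convergence. These sums have the same trace.

By Proposition 6.1, $\tau\circ E_{\mathcal Z}$ is quasidiagonal. So is its restriction $\tau$.

(3)⇒(5). Apply (2)⇒(4) to each $A/P$.

(5)⇒(1). By Proposition 5.4, $\mathrm{dr}\,\iota_A\le1$. Since $\mathrm{dr}\,\mathcal Z=1$, tensoring approximations gives $\mathrm{dr}(\iota_A\otimes\mathrm{id}_{\mathcal Z})\le3$. Up to a flip of tensor factors, this map is $\iota_{A\otimes\mathcal Z}$. So $\mathrm{dr}(A\otimes\mathcal Z)\le3$ by (F4).

Proposition 6.1 now shows that $A\otimes\mathcal Z$ itself is in case (D). Applying Proposition 5.4 and (F4) to it gives $\mathrm{dr}(A\otimes\mathcal Z)\le1$. ∎

**Proof of Corollary C.** Part (a) follows from Theorems A and B.

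For (b), if $A$ is locally subhomogeneous then condition (2) holds by [ENST, Theorem A]. If the primitive quotients have finite decomposition rank, then condition (3) holds.

For (c), the upper bound follows from (b). The lower bound holds because the quotient $\mathcal Z$ is not AF. ∎

In contrast with (c), [T] shows that $C([0,1]^n)\otimes\mathcal Z$ is not locally approximated by subhomogeneous algebras of topological dimension less than $n$.

## 7. Unbounded traces are needed

Liu and Zhang [LZ] used a trace that does not vanish on the range of an index map to obstruct local subhomogeneity. The same mechanism obstructs finite decomposition rank.

**Proposition 7.1.** *There is a separable unital $\mathcal Z$-stable C\*-algebra with nuclear dimension one and infinite decomposition rank, such that every quotient is quasidiagonal and every tracial state on every quotient is quasidiagonal.*

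*Proof.* Let $I$ be the inductive limit of the algebras $I_n=\mathcal K\oplus\mathcal K$, $n\ge1$, under nondegenerate embeddings with multiplicity matrices
$$\begin{pmatrix}2^n&1\\1&2^n\end{pmatrix}.$$
It is a simple stable AF algebra. Let $S$ be the unilateral shift, and put
$$T=S\oplus S^*\in\mathcal M(I_1)\subset\mathcal M(I),\qquad B=C^*(1,T)+I.$$
The projections $p=1-TT^*$ and $q=1-T^*T$ are minimal in the two summands of $I_1$. Thus $B/I$ is commutative, and $B$ is nuclear. Since $I$ is simple and essential, every proper quotient of $B$ is commutative.

In $\mathcal M(I_n)\subset B(\ell^2\oplus\ell^2)$, the projections $p$ and $q$ have equal finite rank. So there $T$ is a finite-rank perturbation of a unitary on $\ell^2\oplus\ell^2$, and $C^*(1,T)+I_n$ is quasidiagonal. These algebras increase to a dense subalgebra of $B$. Hence $B$ is quasidiagonal, and so is every quotient of $B\otimes\mathcal Z$.

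Tracial states vanish on the stable ideal $I\otimes\mathcal Z$. So every tracial state on a quotient of $B\otimes\mathcal Z$ factors through some $C(Y)\otimes\mathcal Z$, and is quasidiagonal.

Let $c=\prod_{j\ge1}\frac{2^j-1}{2^j+1}>0$. Give the minimal projections in the two summands of $I_n$ the positive weights $\alpha_n,\beta_n$ determined by
$$\alpha_n+\beta_n=\prod_{1\le j<n}(2^j+1)^{-1},\qquad \alpha_n-\beta_n=c\prod_{1\le j<n}(2^j-1)^{-1}.$$
These weights are compatible with the connecting maps, so they define a densely finite trace on $I$. Its canonical extension $\tau$ to $B$ satisfies $\tau(p)\neq\tau(q)$.

Let $\Psi$ be any \*-homomorphism from $B$ to an ultraproduct of finite-dimensional algebras. Since $1-p\sim1-q$, cancellation in the ultraproduct shows that $\Psi(p)$ and $\Psi(q)$ are unitarily equivalent. So $t_\omega\Psi(p)=t_\omega\Psi(q)$, and $\tau$ is not quasidiagonal.

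Theorems A and B now give $\dim_{\rm nuc}(B\otimes\mathcal Z)=1$ and $\mathrm{dr}(B\otimes\mathcal Z)=\infty$. ∎
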